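# A Feynman ratchet from Newton's equations: stationary state, rotation and heat current

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two convex bodies are fixed on one axle and collide elastically with two infinite ideal gases at arbitrary temperatures. For every large enough moment of inertia, we prove that this system converges to a unique stationary state. We compute its rotation speed and heat current to leading order and find the values predicted from the Boltzmann equation. In particular, a chiral rotor lifts a load indefinitely. The dynamics is deterministic, and no recollision is neglected.

## 1. Introduction

Smoluchowski and Feynman [14, 5] argued that an asymmetric device cannot rectify thermal fluctuations in equilibrium, and Feynman described how it becomes an engine between two temperatures. Parrondo and Español [13] objected to his estimate of the efficiency, because the axle conducts heat. Van den Broeck, Kawai and Meurs [15, 11] reduced the device to two linked rigid bodies in two ideal gases. For the rotating version, van den Broek and Van den Broeck [16] predicted a stationary angular velocity of order $1/I$, where $I$ is the moment of inertia. Their computation is a formal expansion of a Boltzmann equation, which treats successive collisions as uncorrelated.

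In the mechanical system a particle can hit the body many times. For one gas in equilibrium, these recollisions were controlled by Holley [7] and by Dürr, Goldstein and Lebowitz [4]; see [3] for an interacting gas. Such results concern the time scale on which the velocity relaxes, which here is $I$. The predicted rotation exceeds the fluctuations only after a time $I^2$.

Convergence as $t\to\infty$ was proved for related models by Goldstein, Lebowitz and Ravishankar [6], with a Gibbs measure as stationary state. With two temperatures no invariant measure is known in advance. Its existence is a recurring difficulty for mechanical models, since the system may heat up or accumulate almost frozen particles [10].

We prove that the rotating model has a unique stationary state and that the prediction of [16] is correct. Time tends to infinity at fixed inertia and fixed densities. To our knowledge, neither statement was known for the mechanical dynamics.

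Section 2 defines the model and states the result. Section 3 treats the collisions of a single particle and shows that the gas brakes the rotor at all speeds. In section 4 we show that large energies are rare. In section 5 we derive the balance equations and deduce from them that the rotor repeatedly sweeps away the slow particles, which gives the stationary state.

## 2. The model

### 2.1 Hamiltonian dynamics

The axle has angle $\theta$, angular velocity $\omega$, moment of inertia $I=1/\varepsilon$ and kinetic energy $K=I\omega^2/2$. Between collisions $I\dot\omega=-\tau$, where $\tau=\varepsilon f$ is a constant load.

For $i=1,2$, the axle carries a compact convex body $P_i$ in its own copy of $\mathbb R^2$. The axis is an interior point, taken as the origin, and the boundary is piecewise $C^2$. At a boundary point $q$ with outer normal $n$, set
$$b=q\wedge n,\qquad h=q\cdot n\ge h_0>0 .$$
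Let $D_i$ be the smallest centred disc containing $P_i$, and let $R$ be the larger of the two radii. We assume that the outermost points are corners:

**(A)** $|b|\ge b_0>0$ at the regular points of $\partial P_i$ close to $\partial D_i$.

Every convex polygon satisfies (A).

Each plane contains point particles of mass one, which interact only with the body. A particle of velocity $v$ collides when $u=\omega b-v\cdot n>0$, and then
$$v'=v+jn,\qquad \omega'=\omega-\varepsilon bj,\qquad j=\frac{2u}{1+\varepsilon b^2}. \tag{1}$$
With $\bar\omega=(\omega+\omega')/2$, this gives
$$v\cdot n+\tfrac12 j=b\bar\omega,\qquad \tfrac12|v'|^2-\tfrac12|v|^2=jb\bar\omega . \tag{2}$$

### 2.2 The gases

At time zero, the particles outside $D_i$ form a Poisson process of intensity $\rho_i\varphi_i(v)\,dq\,dv$, where $\varphi_i$ is the Maxwellian at temperature $T_i$. We call these particles *new*. They are the only source of randomness.

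New particles enter $D_i$ as a Poisson process of intensity $dm_i\,dt$, where
$$dm_i=\rho_i\varphi_i(v)\,|v\cdot\nu|\,d\ell\,dv .$$
Here $\nu$ is the normal to the circle and $\ell$ denotes arc length. A particle that leaves never returns. As in [6], the variable
$$X_t=(\theta \bmod 2\pi,\ \omega,\ \text{particles in } D_1 \text{ and } D_2)$$
is therefore a Markov process.

By the standard argument based on Liouville's theorem [1], grazing, corner, simultaneous and accumulating collisions occur only for a null set of data. The state space $\mathcal X$ consists of the finite configurations from which the process is almost surely defined for all time. It is invariant and has full Lebesgue measure.

### 2.3 The stationary state

Set
$$\lambda_i=\rho_i\sqrt{\frac{8T_i}{\pi}}\oint_{\partial P_i}b^2\,d\ell,\qquad B_i=\oint_{\partial P_i}b^3\,d\ell,\qquad \lambda=\lambda_1+\lambda_2,$$
$$T_*=\frac{\lambda_1T_1+\lambda_2T_2}{\lambda},\qquad f_*=\sum_i\rho_iB_i\,(T_i-T_*).$$
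Let $Q_i(t)$ be the energy that the axle has received from gas $i$ up to time $t$.

**Proposition 1.** *Fix the bodies, the positive numbers $\rho_i,T_i$, and $f_0>0$. There is $\varepsilon_0>0$ such that the following holds for $\varepsilon\le\varepsilon_0$ and $|f|\le f_0$.*

*(i) The process has a unique stationary probability on $\mathcal X$, and converges to it in total variation from every $x\in\mathcal X$. The limits*
$$\Omega=\lim_{t\to\infty}\frac{\theta(t)}t,\qquad \Phi_i=\lim_{t\to\infty}\frac{Q_i(t)}t$$
*exist almost surely, are deterministic and do not depend on $x$.*

*(ii) These limits satisfy*
$$\Omega=\varepsilon\,\frac{f_*-f}{\lambda}+O(\varepsilon^{11/10}),\qquad \Phi_i=\varepsilon\lambda_i(T_i-T_*)+O(\varepsilon^{11/10}). \tag{3}$$

For $f=0$, the first formula is equation (6) of [16]. The stall load $f_*$ is in general nonzero:
$$f_*=(T_1-T_2)\,\frac{\rho_1B_1\lambda_2-\rho_2B_2\lambda_1}{\lambda}.$$
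For example, the triangle with vertices $(-1,-1)$, $(5,-1)$, $(-1,2)$ has $B=-42/5$, and a centred square has $B=0$.

If $T_1>T_2$ and $f$ lies strictly between $0$ and $f_*$, the device is an engine for small $\varepsilon$. Its efficiency is
$$\frac{\tau\Omega}{\Phi_1}=\varepsilon\,\frac{f(f_*-f)}{\lambda_1\lambda_2(T_1-T_2)}+O(\varepsilon^{11/10}).$$
The heat current does not vanish at stall, as argued in [13].

In what follows $\varepsilon$ is small. The constants $C,c>0$ depend neither on $\varepsilon$ nor on the initial state.

## 3. Collisions with the rotor

### 3.1 A single particle

The next estimates hold whatever the other particles do.

**Proposition 2.** *Suppose that a particle stays in its disc during $[0,t]$. Let $J$ be the sum of its impulses $j$, and let $W=\sup_{[0,t]}|\omega|$.*

*(i) One has $J+\sup|v|\le C(|v(0)|+|v(t)|)$. The total variation of its energy is at most $C(|v(0)|^2+|v(t)|^2)$. Its speed stays within $CW$ of $|v(0)|$.*

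*(ii) At some time its speed is at most $C/t$. If $\omega$ keeps its sign and $|\omega|\ge w$ throughout, then $t\le C/w$.*

*(iii) The impulses that follow any one of its collisions add up to at most $CW$. There are none if that collision has $u>2RW$.*

*Proof.* (i) We have the virial identity
$$d(q\cdot v)=|v|^2\,ds+h\,dJ. \tag{4}$$
It gives $h_0J\le R(|v(0)|+|v(t)|)$. Moreover $\sup|v|\le|v(0)|+J$, and the variation of the energy is at most $J\sup|v|$. By (2), and the bound on $J$ applied to $[0,s]$,
$$\big||v(s)|^2-|v(0)|^2\big|\le CW\,(|v(s)|+|v(0)|).$$

(ii) By (4), $|q|^2/2$ is a convex function of time with values in $[0,R^2/2]$. On the middle third of $[0,t]$ we thus have $|q\cdot v|\le C/t$, and then $\int|v|^2\le C/t$. This gives the first claim.

The path covered in the middle third has length at most $C$. Since $|q|\ge h_0$, the polar angle of the particle changes by at most $C$. The particle cannot cross the segment joining the axis to an outermost point of the body. Hence $wt/3\le C+2\pi$.

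(iii) Restart time just after the given collision. Let $p$ be its position and $n_0$ its normal, and write $v_0=v(0)$ and $\bar v(s)=(q(s)-p)/s$. Points of the body move at speed at most $RW$. By convexity, at any later collision,
$$\bar v\cdot n_0\le RW,\qquad \bar v\cdot n\ge-RW. \tag{5}$$
By (1), $v_0\cdot n_0\ge u-RW$. At the first recollision $\bar v=v_0$, so (5) forces $u\le2RW$.

Let $A$ be a large constant. If $|v_0|\le AW$, the bound $J\le CW$ follows from (i). Suppose that $|v_0|>AW$. We use a quantity familiar from collision counting for hard spheres [8]:
$$y=q-p-sv=s(\bar v-v).$$
It is constant in free flight. At a collision, by (2) and (5), $|y|^2$ increases by $2s^2j(b\bar\omega-\bar v\cdot n)\le4RWs^2j$. Therefore
$$|\bar v-v|^2\le4RWJ. \tag{6}$$
By (i), this gives $|\bar v-v|\le CA^{-1/2}|v_0|$ and $|\bar v|\ge|v_0|/2$.

We show by induction that $n\cdot n_0\ge1/2$ at each recollision. If this held at the earlier ones, then $v\cdot n_0$ has not decreased, so $|\bar v\cdot n_0|\le RW$. Just before the collision $v\cdot n<RW$, so (5) and (6) give $|\bar v\cdot n|\le CA^{-1/2}|\bar v|$. Both normals are thus almost perpendicular to $\bar v$. In the plane this means $n=\pm n_0+O(A^{-1/2})$. The sign is positive, because
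$$p\cdot n_0\ge h_0,\qquad p\cdot n=h-s\,\bar v\cdot n\ge h_0-CA^{-1/2}.$$

Just after the last recollision, (5) and (6) now give
$$J/2\le(v-v_0)\cdot n_0\le2RW+\sqrt{4RWJ}.$$
Hence $J\le CW$. ∎

### 3.2 First collisions

A new particle has no influence before its first collision. Given the collisions up to time $s$, the free trajectories that have not yet met the body therefore still form a Poisson process. In the coordinates of first contact, Liouville measure is $u\,d\ell\,dv\,ds$. So, in the filtration generated by the collisions, the first collisions of new particles of gas $i$ have compensator
$$\chi\,u_+\,\rho_i\varphi_i(v)\,dv\,d\ell\,ds. \tag{7}$$
Here $\chi$ is the indicator that the backward free trajectory was outside the disc at time $0$ and has not met the body since. We use three properties of (7).

**(a)** If the backward trajectory met the body at a time $s'<s$, then $u\le2R\sup_{[s',s]}|\omega|$. This is the convexity argument of (5), reversed in time.

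**(b)** First collisions with $u\le r$ have rate at most $Cr^2$.

**(c)** Over an interval of length $S\ge1$, the integral of $1+|v|^2$ against (7) is at most $CS$. Indeed, each free trajectory is counted at most once, and only if it visits the disc during the interval.

Replacing $\chi$ by $1$ gives the Boltzmann approximation, which we expand as in [16]. If $\xi$ is a centred Gaussian of variance $T$, then
$$\mathbb E(r-\xi)_+^2=\frac T2+r\sqrt{\frac{2T}\pi}+\frac{r^2}2+O(|r|^3),\qquad \mathbb E(r-\xi)_+^3=T\sqrt{\frac{2T}\pi}+O(|r|)$$
for bounded $r$. A collision gives the axle the angular momentum $-bj$ and the energy $-bj\omega+\varepsilon b^2j^2/2$. Since $\oint b\,d\ell=0$, the Boltzmann torque and power for $|\omega|\le1$ are
$$F_i(\omega)=-\lambda_i\omega+\rho_iB_i(\varepsilon T_i-\omega^2),\qquad \Pi_i(\omega)=\lambda_i(\varepsilon T_i-\omega^2), \tag{8}$$
up to errors $O(\varepsilon^2+\varepsilon|\omega|+|\omega|^3)$.

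### 3.3 Positivity of the friction

When $\omega$ is of order one, recollisions are not a small correction. The sign of the friction then comes from an identity of the Bochkov–Kuzovlev and Jarzynski type [2, 9]. By the *entry data* of a particle we mean its position and velocity on entering the disc, rotated by $-\theta$.

**Proposition 3.** *For every $\omega_*>0$ there are $\kappa,c,C>0$ with the following property. If $|\omega_0|\ge\omega_*$, there is a function $g$ of the entry data such that*
$$-|v|^2/2\le g\le C\omega_0^2,\qquad \int g\,dm_i\ge c\,\omega_0^2,$$
*and a particle gains at least the energy $g$ whenever $|\omega-\omega_0|\le\kappa|\omega_0|$ during its stay.*

*Proof.* Suppose first that $|\omega_0|$ is large. Take a particle entering with speed in $[1,2]$, within an angle $\pi/4$ of the inward radius. By Proposition 2(ii) it leaves within a time $C/|\omega_0|$, so it must collide. Its first collision is within $C/|\omega_0|$ of the circle, where (A) gives $j\ge c|\omega_0|$. By Proposition 2(i), its exit speed is at least $c|\omega_0|$. Take $g=c\omega_0^2$ on these data and $g=-|v|^2/2$ elsewhere.

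Now fix any $\omega_0\ne0$, and let $\Delta$ be the energy gain when the body rotates exactly at this speed. In the rotating frame the motion of the particle is autonomous and preserves Liouville measure. By Proposition 2(ii), the particle leaves the disc in both directions of time. The map from entry to exit is therefore almost everywhere a bijection preserving $|v\cdot\nu|\,d\ell\,dv$. Consequently
$$\int e^{-\Delta/T_i}\,dm_i=\int dm_i .$$
Fast particles that collide once, at a point where $b\ne0$, have $\Delta\neq0$. Since $e^{-r}>1-r$ for $r\ne0$, we get $\int\Delta\,dm_i>0$.

Almost every trajectory has finitely many contacts with the body, all transversal and at regular points. By (2), its gain is continuous under uniformly small changes of the function $\omega(\cdot)$. Let $g_\kappa$ be the infimum of the gain over all motions with $|\omega-\omega_0|\le2\kappa|\omega_0|$, truncated above at $1/\kappa$. Then $g_\kappa\ge-|v|^2/2$, and $g_\kappa\uparrow\Delta$ almost everywhere as $\kappa\downarrow0$. Its integral is thus positive for small $\kappa$.

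The same function works in a neighbourhood of $\omega_0$. Compactness of the remaining range of $\omega_0$ ends the proof. ∎

## 4. Bounds on the energy

A large cloud of nearly immobile particles can hold energy for a very long time, so we leave that energy out. For $\delta>0$, set
$$e(v)=\big(\tfrac12|v|^2-\delta^2\big)_+,\qquad \mathcal E=K+\sum_{\text{particles in the discs}}e(v).$$
For a time interval, let $\mathcal V$ be the sum, over its collisions, of the absolute changes of $\min(|v|^2/2,\delta^2)$. This measures the failure of $\mathcal E$ to be conserved.

Apply Proposition 2(i) between the first and last times at which a particle has $|v|^2\le2\delta^2$. At most two further collisions of that particle contribute to $\mathcal V$. Thus
$$\text{each particle contributes at most } C\delta^2 \text{ to } \mathcal V \text{ during its whole stay.} \tag{9}$$

**Proposition 4.** *One can choose constants $\eta,a\in(0,1/2)$ and $A_1>0$ such that the following holds with*
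$$S=\eta/\varepsilon,\qquad \delta=A_1\varepsilon,\qquad E_*=\varepsilon^{-1/5}.$$
*If $E\ge\max(\mathcal E(0),E_*)$, there is an event of probability at least $1-\varepsilon^2$ on which*
$$\mathcal V_{[0,S]}\le aE\quad\Longrightarrow\quad \sup_{[0,S]}\mathcal E\le2E\ \text{ and }\ \mathcal E(S)\le(1-a)E .$$

The proof is given in the Appendix.

Divide time into blocks $[kS,(k+1)S]$. For block $k$, let $\mathcal V_k$ be the value of $\mathcal V$, let $M_k=\sup\mathcal E$, and let $Z_k$ be the sum of $1+|v|^2$ over the entering particles. Then
$$\mathbb E(Z_k-CS)_+\le\varepsilon^2. \tag{10}$$
The load does work at most $f_0\eta\sqrt{2\varepsilon M_k}$ in the block. Conservation of energy therefore gives, at any time in the block,
$$\mathcal E+\sum_{\text{exits since }kS}e(v)\le2\big(\mathcal E(kS)+\mathcal V_k+Z_k+1\big). \tag{11}$$

Call the block *hot* if $M_k>4E_*$, and *cool* otherwise. In a cool block,
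$$|\omega|\le w:=3\varepsilon^{2/5}.$$
Set $H_k=S+\mathcal E(kS)+\mathcal V_k+Z_k$, and write $\langle Y_k\rangle=\limsup_n n^{-1}\sum_{k<n}\mathbb EY_k$.

**Proposition 5.** *From every initial state,*
$$\langle\mathbf 1_{k\text{ hot}}\rangle\le\varepsilon^{11/10},\qquad \langle H_k\mathbf 1_{k\text{ hot}}\rangle\le C\varepsilon^{1/10},\qquad \limsup_n\frac{\mathbb E\,\mathcal E(nS)}{nS}\le C\varepsilon^{6/5}.$$

*Proof.* Let $E_k=\max(\mathcal E(kS),E_*)$, and apply Proposition 4 to block $k$ with $E=E_k$. Call the block *exceptional* if the event of that proposition fails or if $\mathcal V_k>aE_k$.

By (9), $\langle\mathcal V_k\rangle\le C\delta^2S\le C\varepsilon$. Hence
$$\langle\mathbf 1_{\rm exc}\rangle\le\varepsilon^2+C\varepsilon/E_*\le C\varepsilon^{6/5},\qquad \mathbb E[E_k\mathbf 1_{\rm exc}]\le\varepsilon^2\,\mathbb EE_k+\mathbb E\mathcal V_k/a .$$
With $x_k=E_k-E_*$, Proposition 4 and (11) give
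$$x_{k+1}\le(1-a)x_k+2(E_k+\mathcal V_k+Z_k+1)\mathbf 1_{\rm exc}.$$
Sum the expectations, use (10), and absorb the term $2\varepsilon^2\,\mathbb Ex_k$. We obtain
$$\langle x_k\rangle+\limsup_n\mathbb Ex_n/n\le C\varepsilon^{1/5}. \tag{12}$$
This contains the third claim.

Next let $y_k=\log(E_k/E_*)$. On a block that is not exceptional, $y_{k+1}\le(y_k-a)_+$. On an exceptional block, by (11),
$$y_{k+1}\le y_k+C\log(1/\varepsilon)+\mathcal V_k/E_*+(Z_k-CS)_+ .$$
Summing gives $\langle\mathbf 1_{y_k\ge a}\rangle\le C\varepsilon^{6/5}\log(1/\varepsilon)$. A hot block is exceptional or has $y_k\ge a$, which proves the first claim. The second follows from the first, together with (10), (12) and the bound on $\langle\mathcal V_k\rangle$. ∎

## 5. Rotation and heat current

### 5.1 The balance equations

Let $L_i(t)$ be the angular momentum that the axle has received from gas $i$.

**Proposition 6.** *From every initial state,*
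$$L_i(t)=\mathcal M_i(t)+\int_0^tF_i(\omega)\,ds+\mathcal R_i(t),\qquad Q_i(t)=\mathcal M_i'(t)+\int_0^t\Pi_i(\omega)\,ds+\mathcal R_i'(t).$$
*The martingales $\mathcal M_i,\mathcal M_i'$ are the compensated sums over first collisions of new particles. The remainders have expected total variation at most $C\varepsilon^{11/10}t+o(t)$ on $[0,t]$.*

*Proof.* It suffices to take $t=nS$. We treat the first collisions of new particles, and then all other collisions.

*First collisions.* Suppose that blocks $k-1$ and $k$ are cool. We claim that, in block $k$, $\chi=0$ implies $u\le Cw$. If $|v|\le2R/S$, this is immediate. Otherwise the backward trajectory leaves the disc within a time $S$, and (a) applies. By (b), the compensators in block $k$ thus have the rates (8), up to $O(w^3)=O(\varepsilon^{6/5})$.

In any other block, (c) bounds the compensators by $CS(1+\sup\omega^2)\le C(S+M_k)$. The integrals of (8) satisfy the same bound. By (11) and Proposition 5, these blocks contribute $O(\varepsilon^{11/10})$ per unit time.

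*Other collisions.* Let $C_0$ be a large constant. Call a particle *ordinary* if it is new, enters with speed at least $C_0w$, and both its entry block and the next one are cool. By Proposition 2(i) and (ii), it keeps at least half of its speed and leaves within a time $C/w<S$. By Proposition 2(iii), its recollisions have total impulse at most $Cw$, and they occur only if its first collision has $u\le2Rw$. By (b) and (2), ordinary particles contribute $O(w^3)$ per unit time to the impulse and to the energy transfer.

Consider the remaining particles. Entries with speed below $C_0w$ have rate $O(w^3)$. Together with (10) and Proposition 5, this gives
$$\mathbb E\sum_{\text{not ordinary}}(1+|v_{\rm in}|^2)\le C\varepsilon^{11/10}t+o(t),$$
where $v_{\rm in}$ is the velocity at entry, or at time $0$. By Proposition 2(i), each such particle contributes at most $C(1+|v_{\rm in}|^2+|v_{\rm end}|^2)$, where $v_{\rm end}$ is its velocity at exit, or at time $t$.

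If its stay meets no hot block, then $|v_{\rm end}|\le|v_{\rm in}|+Cw$. Otherwise let $s\le t$ be the last time of its stay that lies in a hot block $k$. Then $|v_{\rm end}|^2\le C(1+e(v(s)))$, and $s$ is either its exit time or the end of that block. By (11), the sum of $e(v(s))$ over all particles assigned to block $k$ is at most $2H_k$. Proposition 5 ends the proof. ∎

Write $\mu_p=t^{-1}\,\mathbb E\int_0^t\omega^p\,ds$, and let $t=nS\to\infty$. Proposition 5 gives
$$\limsup\frac1t\,\mathbb E\int_0^t(1+\omega^2)\,\mathbf 1_{\rm hot}\,ds\le C\varepsilon^{11/10}, \tag{13}$$
so that $|\tau\mu_1|\le C\varepsilon w+o(1)$.

Take expectations in the energy balance $K(t)-K(0)=Q_1+Q_2-\tau\int_0^t\omega\,ds$. Propositions 5 and 6 yield
$$\mu_2=\varepsilon T_*+O(\varepsilon^{11/10})+o(1). \tag{14}$$
Next use $I(\omega(t)-\omega(0))=L_1+L_2-\tau t$, where $\mathbb E|\omega(t)|=O(\sqrt t)$. With (14), we obtain
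$$\mu_1=\varepsilon\frac{f_*-f}\lambda+O(\varepsilon^{11/10})+o(1),\qquad \frac{\mathbb EQ_i(t)}t=\varepsilon\lambda_i(T_i-T_*)+O(\varepsilon^{11/10})+o(1). \tag{15}$$

### 5.2 Removal of the slow particles

So far we have no bound on the number of particles in the discs. It comes from (14), which forces the axle to move. Let
$$\mathcal C=\Big\{x\in\mathcal X:\ |\omega|\le1,\ \sum_{\text{particles}}(1+|v|)\le\varepsilon^{-3/4}\Big\}.$$
Let $\pi_0$ be the uniform law on the states with empty discs and $\omega\in[-1,0]$.

**Proposition 7.** *(i) For every $x\in\mathcal X$,*
$$\liminf_{t\to\infty}\frac1t\int_0^t\mathbb P_x(X_s\in\mathcal C)\,ds\ge c\,\varepsilon^{1/5}.$$
*(ii) There are an integer $t_0$ and $c_\varepsilon>0$ such that $\mathbb P_x(X_t\in\cdot)\ge c_\varepsilon\pi_0$ for all $x\in\mathcal C$ and $t\in[t_0,t_0+1]$.*

*Proof.* (i) Choose $s$ uniformly in $[0,t]$, with $t$ large, and set $w_0=\sqrt{\varepsilon T_*}/2$. By (13) and (14),
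$$\mathbb P(|\omega(s)|\ge w_0)\ge c\,\varepsilon/w^2\ge c\,\varepsilon^{1/5}.$$
Let $t_*=C\varepsilon^{-1/2}$ exceed the maximal stay allowed by Proposition 2(ii) at angular speed $w_0/2$. With probability $1-O(\varepsilon^{11/10})$, the interval $[s,s+t_*]$ meets only cool blocks.

In that case Proposition 6 splits the change of $I\omega$ on this interval into three parts:

- a martingale, which can be restricted to times with $|\omega|\le w$, and whose supremum then has mean $O(\sqrt{t_*})=O(\varepsilon^{-1/4})$;
- a drift of size $O(wt_*)$;
- a remainder of mean $O(\varepsilon^{11/10}t_*)$.

By Markov's inequality, their sum reaches $Iw_0/2=c\varepsilon^{-1/2}$ with probability $O(\varepsilon^{1/4})$. This is much smaller than $\varepsilon^{1/5}$.

With probability at least $c\varepsilon^{1/5}$, therefore, $\omega$ keeps its sign and $w_0/2\le|\omega|\le w$ on $[s,s+t_*]$. Every particle present at time $s$ then leaves. For those that enter in the meantime, $\sum(1+|v|)\le C\sum(1+|v_{\rm in}|)$. The right side has mean $O(t_*)$, so it exceeds $\varepsilon^{-3/4}$ with probability $O(\varepsilon^{1/4})$. Hence $X_{s+t_*}\in\mathcal C$ with probability at least $c\varepsilon^{1/5}$.

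(ii) We let exactly two particles enter before time $t$, both with speed of order $1/\varepsilon$. By Proposition 2(i), as long as $|\omega|\le10$, the initial particles change $\omega$ by $O(\varepsilon^{1/4})$ in total.

The first particle enters before time $1$. It hits an arc where $b$ is negative and raises $\omega$ by an amount in $[3,4]$. By Proposition 2(iii) it does not collide again. The measure of such entry data is bounded below, uniformly in $x\in\mathcal C$. Afterwards $\omega\in[1,6]$, so the discs are empty at a fixed time $t_1$.

The second particle hits an arc where $b$ is positive, at a time $s\in[t_1+1,t_1+1+4\pi]$. It changes $\omega$ by $\zeta\in[-8,-1/2]$ and leaves. By (1) and (7), the pair $(s,\zeta)$ has a density bounded below on this rectangle.

Take an integer $t_0\ge t_1+20$. Given the state at time $t_1$, we have
$$\omega(t)=\text{const}+\zeta,\qquad \theta(t)=\text{const}+\zeta\,(t-s).$$
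This map has bounded Jacobian, and its image covers all angles and all $\omega\in[-1,0]$. ∎

### 5.3 Proof of Proposition 1

Combining the two parts of Proposition 7 gives, for every $x\in\mathcal X$ and every measurable set $\mathcal A$,
$$\liminf_n\frac1n\sum_{k<n}\mathbb P_x(X_k\in\mathcal A)\ge c'_\varepsilon\,\pi_0(\mathcal A).$$
A set of positive $\pi_0$-measure is thus reached from every state with probability bounded below, and hence almost surely. So the chain $(X_k)$ is Harris recurrent. The set $\mathcal C$ is small and is visited with positive mean frequency, so the chain is positive. It is aperiodic because $\pi_0(\mathcal C)=1$ and Proposition 7(ii) holds at two consecutive integers.

An aperiodic positive Harris chain has a unique invariant probability. From every state, it converges to that probability in total variation and satisfies the strong law for integrable functions [12, Theorems 13.3.3 and 17.1.7]. By uniqueness, this probability is invariant in continuous time. The convergence extends to real times because Markov operators contract total variation.

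The total variations of $\theta$ and $Q_i$ over unit intervals have bounded mean in time average, by (c) and Propositions 5 and 6. By Fatou's lemma they are integrable in the stationary state. Apply the strong law to the chain formed by $X_k$ and the entries during $[k,k+1]$. This gives the limits $\Omega$ and $\Phi_i$, and proves (i).

By (14), $\theta(t)/t$ is bounded in $L^2$. By conservation of energy, $|Q_i(t)|$ is at most the initial energy, plus the energy that has entered, plus $|\tau|\,|\theta(t)-\theta(0)|$. So $Q_i(t)/t$ is also bounded in $L^2$. The expectations therefore converge to $\Omega$ and $\Phi_i$, and (15) gives (3). ∎

## 6. Conclusion

For a heavy rotor, the mechanical ratchet has a unique stationary state at any pair of temperatures. The Boltzmann approximation gives its rotation and heat current correctly to leading order. The Boltzmann expansion is needed only at small angular velocity, since Proposition 3 controls all other speeds.

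The proof requires large inertia and does not give a stationary state for a light rotor. The refrigeration effect also predicted in [16] is of order $\varepsilon^2$ for the loads considered here, which is below the precision of (3).

## Appendix

We prove Proposition 4. The parameters are chosen in the order $\omega_*$, $\gamma\le1/6$, $\eta$, $A_1$, $a$, where $\omega_*$ and $\gamma$ are auxiliary. All are small except $A_1$, which is large. Constants $C$ do not depend on these parameters, while $C_*$ and $c_*$ may depend on $\omega_*$. We write $\mathcal V=\mathcal V_{[0,S]}$ and assume throughout that $\mathcal V\le aE$, with $a\le\eta$.

We use four functions of time:

- $G$ is the sum of $e(v)$ over the initial particles still in the discs;
- $O$ is the same sum over the initial particles that have left;
- $U$ is the kinetic energy of the new particles in the discs;
- $Y$ is the work done on the axle by the new particles and the load.

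Conservation of energy gives
$$|K+G+O-\mathcal E(0)-Y|\le\mathcal V,\qquad \mathcal E\le K+G+U. \tag{16}$$

**The initial particles.** We claim that
$$G(s)\le C\,(O(S)+\mathcal V)\qquad\text{for } s\in[\gamma S,(1-\gamma)S]. \tag{17}$$
Take an initial particle that is inside at time $s$ and has $e(v(s))>0$. By Proposition 2(ii), at some earlier time its speed was at most $C/(\gamma S)$. This is a small fraction of $\delta$ when $A_1$ is large. The particle has therefore contributed at least $\delta^2/2$ to $\mathcal V$.

By Proposition 2(i), applied from that earlier time, its speed after $s$ stays above $|v(s)|/C$. By Proposition 2(ii), it leaves before time $S$. Finally $|v(s)|^2\le C(e(v_{\rm exit})+\delta^2)$. Summing over the particles gives (17).

Suppose now that, for some $\alpha\ge a$,
$$U\le\alpha E,\qquad Y(s')-Y(s)\le\alpha E\qquad(0\le s\le s'\le S). \tag{18}$$
Then $\sup\mathcal E\le(1+3\alpha)E$ by (16). If moreover $\mathcal E(S)>(1-a)E$, then (16) gives $O(S)\le4\alpha E$, and $K+G+O\ge(1-5\alpha)E$ at all times. With (17), we conclude that under (18),
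$$\mathcal E(S)>(1-a)E\quad\Longrightarrow\quad|K-E|\le C\alpha E\ \text{ on }[\gamma S,(1-\gamma)S]. \tag{19}$$

**Case $\varepsilon E\le\omega_*^2$.** Set $W=3\sqrt{\varepsilon E}\le1$, so that $W^2S=9\eta E$. Let $C_0$ be a large constant. With probability at least $1-\varepsilon^2$, the following four statements hold.

1. The compensated work of the first collisions with $|\omega(s-)|\le W$ stays below $E^{3/4}$ in absolute value.
2. At most $CW^2S$ first collisions have $u\le2RW$.
3. At most $CW^3S+\sqrt E$ particles enter with speed below $C_0W$.
4. For every $s\le S$, the sum of $|v_{\rm in}|^2$ over the particles that entered during $[s-C/|v_{\rm in}|,s]$ is at most $\sqrt E$.

For the first statement, the jumps are at most $CW(1+|v|^2)$. The Burkholder–Rosenthal inequality bounds the $L^p$ norm of the supremum by $C_p\sqrt E$, and $E\ge\varepsilon^{-1/5}$. The second and third are Poisson tail bounds, using (b). For the fourth, the supremum over a unit interval of $s$ is dominated by a Poisson sum with all moments bounded, and we take a union bound.

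Let $\sigma$ be the first time at which $\mathcal E>2E$, or $S$ if there is none. On $[0,\sigma]$ we have $K\le2E+\mathcal V$, hence $|\omega|\le W$. By Proposition 2, a particle entering faster than $C_0W$ keeps its speed within a factor two and leaves within a time $C/|v_{\rm in}|$. A slower one has energy at most $CW^2$. Statements 3 and 4 give
$$U\le C\omega_*\eta E\qquad\text{on }[0,\sigma].$$

By statement 2, Proposition 2(iii) and (2), the recollisions of new particles exchange at most the energy $CW^4S$. Replacing $\chi$ by $1$ changes the compensator of the work by at most $CW^4S+C$. The first term comes from (a) and (b). The second comes from the free trajectories that were in the discs at time $0$. The load does work $O(1)$. Using (8) and statement 1, we find for $s\le s'\le\sigma$
$$Y(s')-Y(s)\le-\lambda\int_s^{s'}\omega^2+C\omega_*\eta E. \tag{20}$$

By (16), $\mathcal E<2E$ on $[0,\sigma]$. Thus $\sigma=S$, and (18) holds with $\alpha=C\eta$. Suppose that $\mathcal E(S)>(1-a)E$. Then (19) gives $\omega^2\ge\varepsilon E$ on at least half of the block, and (16) and (20) give
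$$\mathcal E(S)\le\big(1+a-\tfrac12\lambda\eta+C\omega_*\eta\big)E.$$
This is a contradiction if $C\omega_*\le\lambda/4$ and $a\le\lambda\eta/8$.

**Case $\varepsilon E>\omega_*^2$.** Set $\omega_0=\sqrt{2\varepsilon E}$, and let $g_\pm$ be the functions of Proposition 3 for $\pm\omega_0$. The entry data form a Poisson process of intensity $dm_i\,dt$, because $m_i$ is rotation invariant and $\theta$ is predictable. With probability at least $1-\varepsilon^2$, the following three statements hold.

1. The sum of $1+|v_{\rm in}|^2$ over all entries is at most $CS$.
2. The same sum over the entries outside $[\gamma S,(1-2\gamma)S]$ is at most $C\gamma S$.
3. For both signs, the sum of $g_\pm$ over the entries in $[\gamma S,(1-2\gamma)S]$ is at least $c_*\eta E$.

Here $S\le\eta E/\omega_*^2$, so (11) gives $K\le CE$ and $\omega^2\le C\varepsilon E$. By Proposition 2(i), the maximal energies of the new particles add up to at most $CS(1+\varepsilon E)\le C_*\eta E$. The load does work at most $C\eta\sqrt{\varepsilon E}=o(\eta E)$. Hence (18) holds with $\alpha=C_*\eta$, and $\sup\mathcal E\le2E$ for small $\eta$.

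Suppose that $\mathcal E(S)>(1-a)E$. For small $\eta$, (19) gives $\big||\omega|-\omega_0\big|\le\kappa\omega_0$ on $[\gamma S,(1-\gamma)S]$. The sign of $\omega$ is constant there, since all particle speeds are $O(\sqrt E)$ and one collision changes $\omega$ by $O(\varepsilon\sqrt E)=o(\omega_0)$.

The particles entering during $[\gamma S,(1-2\gamma)S]$ leave within a time $C/\omega_*<\gamma S$. Proposition 3 therefore applies to them. Every other new particle contributes at most its entering energy to $Y(S)+U(S)$. Thus
$$Y(S)+U(S)\le\big(C_*\gamma-c_*+o(1)\big)\eta E.$$
If $C_*\gamma\le c_*/4$ and $a\le c_*\eta/4$, then (16) gives $\mathcal E(S)\le(1-a)E$, a contradiction. ∎
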